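\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\NF}{\mathsf{NF}}
\newcommand{\TST}{\mathsf{TST}}
\newcommand{\TSTI}{\mathsf{TSTI}}
\newcommand{\BPI}{\mathsf{BPI}}
\newcommand{\Amb}{\mathsf{Amb}}
\newcommand{\V}{\mathcal{V}_\Gamma}
\newcommand{\rest}{{\upharpoonright}}

\begin{document}

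\title[Powers of cardinals and New Foundations]{Powers of cardinals without choice\\ and Quine's New Foundations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is proved that in $\ZF$ the order of the cardinals and the operation $\mathfrak{a}\mapsto2^{\mathfrak{a}}$ obey no universal laws beyond the classical ones. Every partial order with a monotone operation $e$, such that $p\leqslant e(p)$ and the relation $e(p)\leqslant q$ is well-founded, can be realized by cardinals with $e$ as the power operation. The proof rests on one cardinal equality, valid in a family of permutation models with finite supports.

The same equality gives a short proof of the theorem of Holmes and Wilshaw that Quine's set theory $\NF$ is consistent, together with two strengthenings. First, $\NF$ is consistent with the Boolean prime ideal theorem and a linear ordering of the universe. Second, $\NF$ is equiconsistent with the simple theory of types with infinity.
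\end{abstract}

\maketitle

\section{Introduction}
Let $\fin(\mathfrak{a})$ denote the number of finite subsets of a set of cardinality $\mathfrak{a}$. Without the axiom of choice, very different cardinals may have the same power. L\"auchli~\cite{Lauchli1961} and Shen~\cite{Shen2021} proved in $\ZF$, respectively, that
\[
2^{\aleph_0\cdot\fin(\mathfrak{a})}=2^{\fin(\mathfrak{a})}
\qquad\text{and}\qquad
2^{\fin(\mathfrak{a})^n}=2^{[\fin(\mathfrak{a})]^n}
\]
for infinite $\mathfrak{a}$ and $n\in\omega$. Thus, in the ordered Mostowski model, an infinite chain of cardinals built from the atoms has a single power. These results, like those of Halbeisen and Shelah~\cite{HalbeisenShelah2001}, belong to a general problem: what does $\ZF$ prove about the powers of cardinals?

The order of the cardinals is by itself subject to no constraint. Jech~\cite{Jech1966} and Takahashi~\cite{Takahashi1968} showed that any partial order can be embedded into it. Karagila~\cite{Karagila2014} obtained such embeddings with dependent choice, and Shen and Zhou~\cite{ShenZhou2025} treated the injective and surjective orders together. The power operation does impose constraints. It is monotone, it satisfies $\mathfrak{a}\leqslant2^\mathfrak{a}$, and the relation $2^\mathfrak{a}\leqslant\mathfrak{b}$ is well-founded. Our main theorem says that there are no others: any partial order with an operation satisfying these three conditions can be realized by cardinals (Theorem~\ref{main}). It follows that one can decide which universal sentences about $\leqslant$ and $\mathfrak{a}\mapsto2^\mathfrak{a}$ are provable in $\ZF$.

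The behaviour of powers without choice is also at the heart of the consistency problem for Quine's $\NF$~\cite{Quine1937}. Specker showed that $\NF$ refutes the axiom of choice~\cite{Specker1953}. He also showed that $\NF$ is consistent if each finite list of sentences of type theory fails to distinguish some set from its power set~\cite{Specker1962}. Holmes~\cite{Holmes1995,HolmesWilshaw}, adapting an argument of Jensen~\cite{Jensen1969}, reduced this to the existence of a family of cardinals that he called a tangled web. The consistency of $\NF$ was finally established by Holmes and Wilshaw~\cite{HolmesWilshaw}. Their construction is intricate and needs $\beth_{\omega_1}$. They expect, but do not prove, that $\NF$ is no stronger than $\TSTI$, the simple theory of types with infinity. To our knowledge it has also remained open whether $\NF$ is consistent with the Boolean prime ideal theorem $\BPI$, or even with a linear ordering of the universe. We settle these questions (Theorem~\ref{nf}):
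\[
\mathrm{Con}(\TSTI)\iff\mathrm{Con}(\NF+\BPI+\text{``$V$ can be linearly ordered''}).
\]
The passage from a web of cardinals to $\NF$ is that of Jensen and Holmes. What is new is the model containing the web.

Both theorems come from a single equality. To a graph $\Gamma$ we attach a version of the Mostowski model, with one ordered set of atoms for each vertex and a generic relation for each edge. Let $\mathfrak{a}_\Sigma$ be the number of atoms belonging to a non-empty set $\Sigma$ of vertices, and let $N(\Sigma)$ consist of these vertices and their neighbours. Then, for every aleph $\kappa$,
\begin{equation}\label{eq:key}
2^{\kappa\cdot\fin(\mathfrak{a}_\Sigma)}=2^{\kappa\cdot|\Sigma|}\cdot\fin(\mathfrak{a}_{N(\Sigma)}).
\end{equation}
The right-hand side does not depend on $\kappa$ when $\kappa\leqslant|\Sigma|$. Moreover, $N(\Sigma)$ may be much larger than $\Sigma$, and a long path in $\Gamma$ postpones such a jump and hides it from the first few power sets. Towers of generic sets go back to Monro~\cite{Monro1973}. That the surjective size of power sets can be raised almost at will is the theme of Fernengel and Koepke~\cite{FernengelKoepke}.

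At the end we show, by a separate short argument, that $\ZF$ does not prove $2^{2^{\fin(\mathfrak{a})}}=2^{2^{\fin(\fin(\mathfrak{a}))}}$ for all infinite $\mathfrak{a}$. This answers the first question of~\cite{Shen2021}.

\section{Basic notions and facts}
German letters denote arbitrary cardinals, and $\kappa,\lambda,\mu,\theta$ denote alephs. The relations $\mathfrak{a}\leqslant\mathfrak{b}$ and $\mathfrak{a}\leqslant^\ast\mathfrak{b}$ express, respectively, the existence of an injection and of a partial surjection in the opposite direction. We write $\wp(x)$ for the power set of $x$, $\fin(x)$ for the set of its finite subsets, and $H^{(m)}$ for the $m$-th iterate of an operation $H$. For permutation models we refer to \cite[Chapters~4 and~6]{Jech1973}.

\begin{definition}
An \emph{exponential order} is a non-empty partial order $\langle P,\leqslant\rangle$ with a function $e\colon P\to P$ such that
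\begin{enumerate}[label=\upshape(E\arabic*), leftmargin=*]
\item $p\leqslant e(p)$;\label{E1}
\item $p\leqslant q$ implies $e(p)\leqslant e(q)$;\label{E2}
\item the relation $\prec$ given by $p\prec q\iff e(p)\leqslant q$ is well-founded.\label{E3}
\end{enumerate}
\end{definition}

Condition \ref{E3} includes Cantor's law $e(p)\nleqslant p$. The following fact is classical (cf.~\cite{FKS2026}).

\begin{fact}[$\ZF$]\label{necessary}
Every non-empty set of cardinals closed under $\mathfrak{a}\mapsto2^\mathfrak{a}$ is an exponential order.
\end{fact}
\begin{proof}
Only \ref{E3} needs an argument. Suppose that a non-empty subset has no $\prec$-minimal element. Take a member $\mathfrak{a}_0$ whose Hartogs number $\aleph(\mathfrak{a}_0)$ is least, and members $\mathfrak{a}_3\prec\mathfrak{a}_2\prec\mathfrak{a}_1\prec\mathfrak{a}_0$. By Sierpi\'nski's inequality, $\aleph(\mathfrak{a}_3)\leqslant2^{2^{2^{\mathfrak{a}_3}}}\leqslant\mathfrak{a}_0$. Hence $\aleph(\mathfrak{a}_3)<\aleph(\mathfrak{a}_0)$, a contradiction.
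\end{proof}

From now on the ground universe satisfies choice and $\GCH$. Graphs are non-empty, undirected and without loops, and a graph is identified with its set of vertices.

\begin{definition}
Let $\Gamma$ be a graph.
\begin{enumerate}[leftmargin=*]
\item For $\Sigma\subseteq\Gamma$, $N(\Sigma)$ is the set of all vertices that belong to $\Sigma$ or are adjacent to a member of $\Sigma$.
\item A \emph{$\Gamma$-structure} is a disjoint union $A=\bigcup_{i\in\Gamma}A_i$ of possibly empty \emph{sorts}, with a linear order on each sort and a symmetric relation $R$ that holds only between points of adjacent sorts. We put $A_\Sigma=\bigcup_{i\in\Sigma}A_i$.
\item An \emph{embedding} is an injection that preserves each sort, the orders, $R$ and the negation of $R$.
\item Let $\theta>|\Gamma|$ be a successor aleph. A $\Gamma$-structure $A$ is \emph{$\theta$-saturated} if $|A|=\theta$ and, for all $\Gamma$-structures $B\subseteq C$ of size less than $\theta$, every embedding of $B$ into $A$ extends to an embedding of $C$.
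\end{enumerate}
\end{definition}

Points of different sorts are never compared by the orders, and points of the same sort are never related by $R$.

\begin{fact}\label{saturated}
Let $\theta>|\Gamma|$ be a successor aleph.
\begin{enumerate}[label=\upshape(\roman*), leftmargin=*, widest=iii]
\item There is a $\theta$-saturated $\Gamma$-structure.
\item Any isomorphism between finite, possibly empty, substructures of two $\theta$-saturated $\Gamma$-structures extends to an isomorphism of the two structures.\label{homog}
\item If $A$ is $\theta$-saturated and $\varnothing\neq J\subseteq\Gamma$, then $A_J$ is $\theta$-saturated as a structure for the subgraph induced on $J$.\label{reduct}
\end{enumerate}
\end{fact}
\begin{proof}
Two $\Gamma$-structures can be amalgamated over a common substructure without identifying points: merge the orders sort by sort and add nothing to $R$. Since $\theta^{<\theta}=\theta$, a structure of size at most $\theta$ has at most $\theta$ subsets of size less than $\theta$, each with at most $\theta$ one-point extensions up to isomorphism. A chain of length $\theta$ realizing all these extensions gives (i). Part (ii) is proved by a back-and-forth construction of length $\theta$. Part (iii) is immediate, since saturation forces every sort to have size $\theta$.
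\end{proof}

Fix $\Gamma$, $\theta$ and a $\theta$-saturated $\Gamma$-structure $A$, and regard the points of $A$ as atoms. Let $G$ be the automorphism group of $A$; its members map each sort onto itself. For finite $E\subseteq A$, let $G_E$ be the pointwise stabilizer of $E$. We say that $E$ \emph{supports} $x$ if every member of $G_E$ fixes $x$. Let $\V$ be the permutation model of all objects that hereditarily have finite supports. Power sets of members of $\V$ are always taken in $\V$, while the size $|\Sigma|$ of a set of vertices is computed in the ground universe.

Two observations will be used repeatedly.
\begin{enumerate}[label=\upshape(\alph*), leftmargin=*]
\item If $g\in G$ maps a finite set of atoms onto itself, then it fixes that set pointwise, because it preserves the sorts and their orders.\label{rigid}
\item If $E\subseteq A$ is finite and $a\in A\setminus E$, then some $g\in G_E$ moves $a$. Indeed, by saturation there is a point $b\neq a$ that is related to $E$ exactly as $a$ is, and Fact~\ref{saturated}\ref{homog} applies.\label{move}
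\end{enumerate}

The next lemma is proved as for Mostowski's model.

\begin{lemma}\label{least}
Every $x\in\V$ has a least support $\supp(x)$.
\end{lemma}
\begin{proof}
Let $F$ be a support of $x$ of least size, and let $F'$ be any support of $x$. Suppose that $a\in F\setminus F'$. Put $E=F\setminus\{a\}$, and let $O$ be the $G_E$-orbit of $a$. For $b\in O$, let $x_b=g(x)$, where $g\in G_E$ and $g(a)=b$. This does not depend on $g$, since $F$ supports $x$. We have $h(x_b)=x_{h(b)}$ for all $h\in G_E$.

By \ref{move}, some member of $G_{E\cup F'}$ sends $a$ to a point $b\neq a$. It fixes $x$, so $x_a=x_b$. Now let $c,d\in O$ be distinct. The points $a,b,c,d$ lie in one sort, so $R$ holds between no two of them. Hence the increasing bijection from $\{a,b\}$ onto $\{c,d\}$, together with the identity on $E$, is an isomorphism of finite substructures. It extends to a member of $G_E$, and therefore $x_c=x_d$. Thus $x_c=x$ for all $c\in O$. This means that $E$ supports $x$, contrary to the choice of $F$.
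\end{proof}

\begin{definition}
For an aleph $\kappa$ and a non-empty $\Sigma\subseteq\Gamma$, let
\[
X(\kappa,\Sigma)=\kappa\times\fin(A_\Sigma).
\]
\end{definition}

This set is fixed by $G$. By \ref{move}, the least support of its element $(\xi,u)$ is $u$.

\begin{lemma}\label{compare}
If $\Sigma\nsubseteq\Sigma'$, then $|X(\kappa,\Sigma)|\nleqslant^\ast|X(\kappa',\Sigma')|$ in $\V$.
\end{lemma}
\begin{proof}
Let $f\in\V$ be a partial function from $X(\kappa',\Sigma')$ to $X(\kappa,\Sigma)$, with support $E$. Choose $i\in\Sigma\setminus\Sigma'$ and $a\in A_i\setminus E$. Every value $f(\xi,u)$ is supported by $E\cup u$, which does not contain $a$. So $(0,\{a\})$ is not a value of $f$.
\end{proof}

\section{The main theorem}
In this section we realize an arbitrary exponential order by cardinals. Everything rests on the following form of \eqref{eq:key}. A function is \emph{equivariant} if it commutes with all members of $G$. An equivariant function between members of $\V$ that are fixed by $G$ belongs to $\V$, and an equivariant bijection preserves supports.

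\begin{lemma}\label{key}
Let $\kappa$ be an aleph, let $\varnothing\neq\Sigma\subseteq\Gamma$, and let $\mu=\max(\kappa,|\Sigma|)$. There is an equivariant bijection from $\wp(X(\kappa,\Sigma))$ onto $X(\mu^+,N(\Sigma))$.
\end{lemma}

We postpone the proof and first deduce the theorem. Only one kind of graph is needed.

\begin{definition}
The \emph{broom with $\lambda$ bristles} is the graph that has $\lambda$ vertices at level $0$ and one vertex at each level $k=1,2,\dots$, two vertices being adjacent exactly when their levels differ by one.
\end{definition}

\begin{theorem}\label{main}
Let $M$ be a countable transitive model of $\ZFC+\GCH$, and let $\langle P,\leqslant,e\rangle$ be an exponential order in $M$. In some symmetric extension of $M$ there is a family $\langle\mathfrak{a}_p\mid p\in P\rangle$ of infinite cardinals such that, for all $p,q\in P$,
\[
2^{\mathfrak{a}_p}=\mathfrak{a}_{e(p)}
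\qquad\text{and}\qquad
p\leqslant q\iff\mathfrak{a}_p\leqslant\mathfrak{a}_q\iff\mathfrak{a}_p\leqslant^\ast\mathfrak{a}_q.
\]
\end{theorem}
\begin{proof}
Work in $M$. By \ref{E3} we can define
\[
r(q)=\sup\{r(p)+1\mid e(p)\leqslant q\}.
\]
The function $r$ is monotone, and $r(p)<r(e(p))$. Choose $\delta$ with $|P|\leqslant\aleph_\delta$, and put
\[
\kappa_p=\aleph_{\delta+r(p)+1},\qquad\lambda_p=\aleph_{\delta+r(e(p))}.
\]
Both depend monotonically on $p$, and
\begin{equation}\label{eq:alephs}
\kappa_p\leqslant\lambda_p,\qquad\lambda_p^+=\kappa_{e(p)}.
\end{equation}

Let $\Gamma$ be the disjoint union of brooms $B_u$ for $u\in P$, where $B_u$ has $\lambda_u$ bristles. For $p\in P$, let $\Sigma_p$ contain the vertices at level $k$ of $B_u$ exactly when $u\leqslant e^{(k)}(p)$. Put $X_p=X(\kappa_p,\Sigma_p)$.

By \ref{E1}, if $\Sigma_p$ contains some level of a broom, then it contains all higher levels. So level $k$ of $B_u$ lies in $N(\Sigma_p)$ exactly when level $k+1$ lies in $\Sigma_p$, that is, when $u\leqslant e^{(k)}(e(p))$. Therefore
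\[
N(\Sigma_p)=\Sigma_{e(p)}.
\]
The set $\Sigma_p$ consists of the bristles of the brooms $B_u$ with $u\leqslant p$, and of at most $\aleph_\delta$ further vertices. Hence $|\Sigma_p|=\lambda_p$. By Lemma~\ref{key} and \eqref{eq:alephs}, in $\V$ the set $\wp(X_p)$ is equinumerous with
\[
X(\lambda_p^+,\Sigma_{e(p)})=X_{e(p)}.
\]

If $p\leqslant q$, then $\kappa_p\leqslant\kappa_q$ and, by \ref{E2}, $\Sigma_p\subseteq\Sigma_q$. So $X_p\subseteq X_q$. If $p\nleqslant q$, then the bristles of $B_p$ lie in $\Sigma_p\setminus\Sigma_q$, and $|X_p|\nleqslant^\ast|X_q|$ by Lemma~\ref{compare}.

The family $\langle X_p\mid p\in P\rangle$ is fixed by $G$, so it belongs to $\V$ and has the required properties there. These properties involve only sets in a fixed level $\wp^\alpha(A)$ of $\V$. By the Jech--Sochor theorem \cite[Theorem~6.1]{Jech1973}, this level is $\in$-isomorphic to $\wp^\alpha(\tilde A)$ for a set $\tilde A$ in some symmetric extension of $M$. Let $\mathfrak{a}_p$ be the cardinality of the image of $X_p$.
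\end{proof}

Fact~\ref{necessary} shows that none of the conditions \ref{E1}--\ref{E3} can be omitted. As an example, consider the \emph{Specker tree} of a cardinal, in which the children of a node $\mathfrak{b}$ are the cardinals $\mathfrak{c}$ with $2^\mathfrak{c}=\mathfrak{b}$. Under the axiom of choice its rank is finite (cf.~\cite{Forster1995}). Theorem~\ref{main} shows that it can contain any prescribed well-founded tree. Indeed, let $e$ send each node to its parent, add a chain of type $\omega$ beyond the root, and put $p\leqslant q$ when $q=e^{(k)}(p)$ for some $k$.

\begin{corollary}\label{universal}
Assume that $\ZF$ is consistent, and read $e(\mathfrak{a})$ as $2^\mathfrak{a}$. A universal sentence in the language $\{\leqslant,e\}$ is provable of the cardinals in $\ZF$ if and only if it follows from the axioms of partial orders, \ref{E1}, \ref{E2} and $e(p)\nleqslant p$. The set of these sentences is decidable.
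\end{corollary}
\begin{proof}
The axioms are provable of the cardinals. Call a finite partial order with a partial operation $e$ a \emph{configuration} if the axioms hold wherever $e$ is defined. If a universal sentence does not follow from the axioms, then the values of its subterms in a counterexample form a configuration in which it fails. The size of this configuration is at most the number of subterms. By Theorem~\ref{main} and the usual metamathematics of forcing, it therefore suffices to prove in $\ZFC$ that every configuration $Q$ extends to an exponential order.

Suppose that $e(p)$ is undefined. Let $L$ be the downward closure of $p$ and of the defined values $e(q)$ with $q\leqslant p$. Let $U$ be the upward closure of the defined values $e(q)$ with $q\geqslant p$. Each member of $L$ is at most each member of $U$. Also $p\notin U$, since $e(q)\leqslant p\leqslant q$ is impossible. If $L\cap U\neq\varnothing$, let $e(p)$ be its unique member. Otherwise let $e(p)$ be a new element lying above exactly the members of $L$ and below exactly those of $U$. In either case we obtain a configuration.

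In $\omega$ such steps we reach a model of the axioms that is generated by $Q$. Suppose that $p_0\succ p_1\succ\cdots$ in it. Since $Q$ is finite, there are $i<j$, $q\in Q$ and $k\leqslant l$ with $p_i=e^{(k)}(q)$ and $p_j=e^{(l)}(q)$. Then $e(p_j)\leqslant p_i\leqslant p_j$, a contradiction. So \ref{E3} holds.
\end{proof}

It remains to prove the key lemma.

\begin{proof}[Proof of Lemma~\textnormal{\ref{key}}]
Write $X=X(\kappa,\Sigma)$. We first claim that
\begin{equation}\label{eq:visible}
\supp(Z)\subseteq A_{N(\Sigma)}\quad\text{for all }Z\in\wp(X).
\end{equation}
Let $F$ support $Z$, and put $E=F\cap A_{N(\Sigma)}$. Let $g\in G_E$ and $(\xi,u)\in Z$. The points of $F\setminus E$ lie in sorts outside $N(\Sigma)$. So they are related neither by the orders nor by $R$ to the points of $u\cup g[u]\subseteq A_\Sigma$. Hence $g\rest(u\cup E)$, together with the identity on $F\setminus E$, is an isomorphism of finite substructures. Extend it to some $h\in G_F$. Then
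\[
g(\xi,u)=h(\xi,u)\in Z.
\]
The same applies to $g^{-1}$, so $E$ supports $Z$. This proves \eqref{eq:visible}.

For finite $E\subseteq A_{N(\Sigma)}$, let
\[
\mathcal{Z}_E=\{Z\in\wp(X)\mid\supp(Z)=E\}.
\]
We next claim that, in the ground universe,
\begin{equation}\label{eq:count}
|\mathcal{Z}_E|=2^\mu=\mu^+.
\end{equation}
By Fact~\ref{saturated}\ref{homog}, the $G_E$-orbit of $(\xi,u)\in X$ is determined by $\xi$, the sorts of the points of $u$, and the finitely many equalities, order relations and $R$-relations among the points of $u\cup E$. The sorts of the points of $u$ belong to $\Sigma$. So there are at most $\kappa\cdot|\Sigma|\cdot\aleph_0=\mu$ orbits. Each member of $\mathcal{Z}_E$ is a union of orbits, and thus $|\mathcal{Z}_E|\leqslant2^\mu$.

For the reverse inequality, define for $a\in A_{N(\Sigma)}$
\[
W(a)=
\begin{cases}
\{\{a\}\}, & \text{if $a\in A_\Sigma$;}\\
\{\{c\}\mid c\in A_\Sigma\text{ and }a\mathrel{R}c\}, & \text{otherwise.}
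\end{cases}
\]
This set is supported by $\{a\}$. For some $i\in\Sigma$, it contains some but not all of the singletons from $A_i$. In the second case this follows from saturation, with $i$ adjacent to the sort of $a$. Since $G$ is transitive on $A_i$, the empty set does not support $W(a)$. Hence $\supp(W(a))=\{a\}$.

Let $E=\{a_0,\dots,a_{m-1}\}$. For $S\subseteq(\kappa\setminus m)\times\Sigma$, put
\[
Z_S=\bigcup_{l<m}\bigl(\{l\}\times W(a_l)\bigr)\ \cup\ \{(\xi,\{c\})\mid c\in A_i\text{ for some $i$ with }(\xi,i)\in S\}.
\]
The set $E$ supports $Z_S$. Any support of $Z_S$ supports each $W(a_l)$, and so includes $E$. Thus $Z_S\in\mathcal{Z}_E$. Distinct sets $S$ give distinct sets $Z_S$, and there are $2^\mu$ of them. This proves \eqref{eq:count}.

Finally, choose one $E$ from each $G$-orbit on $\fin(A_{N(\Sigma)})$, and for each chosen $E$ a bijection $\beta_E\colon\mathcal{Z}_E\to\mu^+$. Define
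\[
\Phi(g(Z))=(\beta_E(Z),\,g[E])\qquad(E\text{ chosen},\ Z\in\mathcal{Z}_E,\ g\in G).
\]
Each $g$ maps $\mathcal{Z}_E$ bijectively onto $\mathcal{Z}_{g[E]}$. If $g[E]=g'[E]$, then $g^{-1}g'\in G_E$ by \ref{rigid}, so $g$ and $g'$ agree on $\mathcal{Z}_E$. Hence $\Phi$ is well defined, and it maps $\mathcal{Z}_{E'}$ bijectively onto $\mu^+\times\{E'\}$ for every $E'\in\fin(A_{N(\Sigma)})$. By \eqref{eq:visible} its domain is all of $\wp(X)$. It is equivariant by construction.
\end{proof}

\section{Consistency results}
We now apply Lemma~\ref{key} to $\NF$; for background see~\cite{Forster1995}. The simple theory of types $\TST$ has variables of types $0,1,2,\dots$ and atomic formulae $x^j=y^j$ and $x^j\in y^{j+1}$. Its axioms are extensionality and comprehension at every type, and $\TSTI$ is $\TST$ with the axiom of infinity. The axioms of $\NF$ are obtained from those of $\TST$ by erasing the types, distinct variables being kept distinct.

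For a sentence $\phi$ of type theory, let $\phi^+$ be the result of raising every type by one. The \emph{ambiguity scheme} $\Amb$ consists of all sentences $\phi\leftrightarrow\phi^+$. We use the following theorem of Specker~\cite{Specker1962}.

\begin{fact}\label{specker}
Let $\Psi$ be a set of sentences of type theory. If $\TST+\Amb+\Psi$ is consistent, then so is $\NF$ together with the sentences obtained from $\Psi$ by erasing the types.
\end{fact}

For a non-empty set $X\in\V$, let
\[
\mathcal{T}(X)=\langle X,\wp(X),\wp^{(2)}(X),\dots;\in\rangle,
\]
with power sets taken in $\V$. Let $\mathcal{T}_n(X)$ be its restriction to the types $0,\dots,n$. The structure $\mathcal{T}(X)$ is a model of $\TST$, and it satisfies $\phi^+$ exactly when $\mathcal{T}(\wp(X))$ satisfies $\phi$. A bijection in $\V$ from $X$ onto $Y$ induces an isomorphism from $\mathcal{T}(X)$ onto $\mathcal{T}(Y)$.

The next lemma says that $n$ power sets see only $n$ steps into the graph. The isomorphism it provides exists in the ground universe and need not belong to $\V$.

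\begin{lemma}\label{local}
Let $\Sigma,\Sigma'\subseteq\Gamma$ be non-empty. Suppose that some isomorphism between the subgraphs induced on $N^{(n)}(\Sigma)$ and $N^{(n)}(\Sigma')$ maps $\Sigma$ onto $\Sigma'$. Then, for every aleph $\kappa$,
\[
\mathcal{T}_n(X(\kappa,\Sigma))\cong\mathcal{T}_n(X(\kappa,\Sigma')).
\]
\end{lemma}
\begin{proof}
Put $J=N^{(n)}(\Sigma)$, and let $H$ be the automorphism group of $A_J$. Every $g\in G$ restricts to a member of $H$. Conversely, by Fact~\ref{saturated}\ref{homog}, every $h\in H$ agrees with some $g\in G$ on any given finite subset of $A_J$.

Let $T_j=\wp^{(j)}(X(\kappa,\Sigma))$. These sets are built from the atoms in $A_\Sigma$ alone. Let $T'_0=T_0$, and let $T'_{j+1}$ consist of all subsets of $T'_j$ that have a finite support in $A_J$ with respect to $H$. We prove by induction that
\begin{equation}\label{eq:local}
T'_j=T_j\quad\text{for all }j\leqslant n.
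\end{equation}
Assume this for some $j<n$. A support with respect to $H$ is a support with respect to $G$, so $T'_{j+1}\subseteq T_{j+1}$.

Conversely, let $Z\in T_{j+1}$. Applying Lemma~\ref{key} $j+1$ times, we obtain an equivariant bijection from $T_{j+1}$ onto a set of the form $X(\lambda,N^{(j+1)}(\Sigma))$. So $Z$ has a support $E\subseteq A_J$ with respect to $G$. Let $h\in H$ fix $E$ pointwise, and let $x\in Z$. Since $x\in T'_j$, it has a finite support $u\subseteq A_J$ with respect to $H$. Choose $g\in G$ agreeing with $h$ on $E\cup u$. Then $h(x)=g(x)\in Z$. The same applies to $h^{-1}$, so $h$ fixes $Z$. Hence $Z\in T'_{j+1}$, and \eqref{eq:local} is proved.

Thus $\mathcal{T}_n(X(\kappa,\Sigma))$ is defined from $\kappa$, the structure $A_J$ and its subset $A_\Sigma$ alone. The same holds for $\Sigma'$ and $J'=N^{(n)}(\Sigma')$. Identify $J$ with $J'$ by the given isomorphism of graphs. By Fact~\ref{saturated}\ref{homog}\ref{reduct}, there is then an isomorphism from $A_J$ onto $A_{J'}$. It maps $A_\Sigma$ onto $A_{\Sigma'}$, and so induces the required isomorphism.
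\end{proof}

We can now construct a finite web of cardinals and apply the argument of Jensen and Holmes to it.

\begin{lemma}\label{ambiguous}
Let $\phi_1,\dots,\phi_m$ be sentences of type theory. There are an $\ell\in\omega$, a graph $\Gamma$ with $|\Gamma|<\aleph_\ell$, and a set $X=X(\kappa,\Sigma)$ in $\V$ with $\kappa\leqslant\aleph_\ell$, such that
\[
\mathcal{T}(X)\models\phi_i\leftrightarrow\phi_i^+\quad\text{for }i=1,\dots,m.
\]
\end{lemma}
\begin{proof}
Choose $n$ so that the sentences involve only the types $0,\dots,n$. By the finite Ramsey theorem, there is an $\ell\in\omega$ such that every colouring of $[\ell]^{n+2}$ with $2^m$ colours has a homogeneous set of size $n+3$. Let $\Gamma$ be the disjoint union of brooms $B_\alpha$ for $\alpha<\ell$, where $B_\alpha$ has $\aleph_\alpha$ bristles. We take $\theta=\aleph_\ell$.

For $s\subseteq\ell$ with $|s|\geqslant2$, list the members of $s$ as $s_0<s_1<\cdots$, and put $s_j=\ell$ for $j\geqslant|s|$. Let $\Sigma_s$ contain the vertices at level $k$ of $B_\alpha$ exactly when $\alpha\leqslant s_{k+1}$. Put
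\[
X_s=X(\aleph_{s_0+1},\Sigma_s).
\]

First, let $|s|\geqslant3$ and $s'=s\setminus\{s_0\}$. We claim that
\begin{equation}\label{eq:shift}
\wp(X_s)\text{ and }X_{s'}\text{ are equinumerous in }\V.
\end{equation}
Level $k$ of $B_\alpha$ lies in $N(\Sigma_s)$ exactly when level $k+1$ lies in $\Sigma_s$, that is, when $\alpha\leqslant s_{k+2}=s'_{k+1}$. So $N(\Sigma_s)=\Sigma_{s'}$. The bristles in $\Sigma_s$ are those of the brooms $B_\alpha$ with $\alpha\leqslant s_1$. So $|\Sigma_s|=\aleph_{s_1}\geqslant\aleph_{s_0+1}$. By Lemma~\ref{key}, $\wp(X_s)$ is equinumerous with $X(\aleph_{s_1+1},\Sigma_{s'})$, which is $X_{s'}$.

Second, suppose that $|s|,|t|\geqslant n+2$ and $s_j=t_j$ for all $j\leqslant n+1$. We claim that
\begin{equation}\label{eq:hidden}
\mathcal{T}_n(X_s)\cong\mathcal{T}_n(X_t).
\end{equation}
We check the hypothesis of Lemma~\ref{local} one broom at a time. The set $\Sigma_s\cap B_\alpha$ consists of all levels from $k_s(\alpha)$ on, where $k_s(\alpha)$ is the least $k$ with $\alpha\leqslant s_{k+1}$.
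\begin{itemize}[leftmargin=*]
\item If $\alpha\leqslant s_{n+1}$, then $k_s(\alpha)=k_t(\alpha)\leqslant n$. We use the identity on $B_\alpha$.
\item If $\alpha>s_{n+1}$, then $k_s(\alpha)>n$. Hence $N^{(n)}(\Sigma_s)\cap B_\alpha$ contains no bristles. It is a one-way infinite path, and $\Sigma_s\cap B_\alpha$ is this path without its first $n$ vertices. The same description applies to $t$. We use the translation of one path onto the other.
\end{itemize}
Since $s_0=t_0$, Lemma~\ref{local} gives \eqref{eq:hidden}.

Now colour each $s\in[\ell]^{n+2}$ by the set $\{i\mid\mathcal{T}(X_s)\models\phi_i\}$. Let $h$ be a homogeneous set of size $n+3$. Let $s$ be $h$ without its greatest member, and let $h'$ be $h$ without its least member. By \eqref{eq:hidden}, homogeneity and \eqref{eq:shift}, in this order,
\begin{align*}
\mathcal{T}(X_h)\models\phi_i
&\iff\mathcal{T}(X_s)\models\phi_i\\
&\iff\mathcal{T}(X_{h'})\models\phi_i
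\iff\mathcal{T}(\wp(X_h))\models\phi_i.
\end{align*}
So $X=X_h$ is as required.
\end{proof}

Halpern~\cite{Halpern1964} proved $\BPI$ in the Mostowski model by means of Ramsey's theorem, and Blass~\cite{Blass1987} isolated the general method. To apply it we need the following theorem of Ne\v{s}et\v{r}il and R\"odl~\cite{NesetrilRodl1977}, found independently by Abramson and Harrington~\cite{AbramsonHarrington1978}.

\begin{fact}\label{nr}
Let $C,D$ be finite linearly ordered structures in a finite relational language, and let $r>0$. There is a finite linearly ordered structure $D'$ with the following property. For every colouring of the embeddings $C\to D'$ with $r$ colours, there is an embedding $h\colon D\to D'$ such that $h\circ f$ has the same colour for all embeddings $f\colon C\to D$.
\end{fact}

\begin{lemma}\label{bpi}
In $\V$, every non-trivial Boolean algebra has a prime ideal.
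\end{lemma}
\begin{proof}
We first show that $A$ has the following property.
\begin{itemize}[leftmargin=2.5em]
\item[$(\ast)$] Let $C\subseteq D\subseteq A$ be finite, and colour the embeddings $C\to A$ with finitely many colours. Then there is an embedding $h\colon D\to A$ such that $h\circ f$ has the same colour for all embeddings $f\colon C\to D$.
\end{itemize}
Regard the sorts occurring in $D$ as unary predicates. Order $C$ and $D$ linearly by placing these sorts one after another in a fixed order. This does not change the set of embeddings $C\to D$. Take $D'$ as in Fact~\ref{nr}. Delete the points of $D'$ that do not lie in exactly one sort. Keep only those $R$-pairs that are symmetric and join adjacent sorts, and forget the order between different sorts. The result is a finite $\Gamma$-structure, which we may take to be a substructure of $A$. Every embedding of $C$ or $D$ into the original $D'$ is still an embedding into it. So $(\ast)$ follows.

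Let $\mathbb{B}\in\V$ be a non-trivial Boolean algebra, and let $E$ support $\mathbb{B}$ with its operations. Then $G_E$ acts on $\mathbb{B}$ by automorphisms. In the ground universe, let $\Omega$ be the compact space of all prime ideals of $\mathbb{B}$, and fix $I_0\in\Omega$. For $x\in\mathbb{B}$ and $g\in G_E$, the set
\[
\Omega_{x,g}=\{I\in\Omega\mid x\in I\leftrightarrow g(x)\in I\}
\]
is closed. An ideal belonging to all these sets is supported by $E$, and hence lies in $\V$. So it suffices to find an ideal in any finitely many of them, say in $\Omega_{x_l,g_l}$ for $l<m$.

Let $C\supseteq E$ be a finite set supporting all the $x_l$, and let $D=C\cup\bigcup_{l<m}g_l[C]$. For each embedding $v\colon E\to A$, choose $\gamma_v\in G$ such that $\gamma_v\circ v$ is the identity on $E$. Given an embedding $f\colon C\to A$, extend $\gamma_{f\rest E}\circ f$ to some $\hat f\in G_E$, and colour $f$ by
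\[
\{l<m\mid\hat f(x_l)\in I_0\}.
\]
The colour does not depend on the extension, since $C$ supports each $x_l$.

Take $h$ as in $(\ast)$, and extend $\gamma_{h\rest E}\circ h$ to some $\hat h\in G_E$. The embeddings $h\rest C$ and $h\circ(g_l\rest C)$ have the same colour, and both agree with $h$ on $E$. Therefore
\[
\hat h(x_l)\in I_0\iff\hat h(g_l(x_l))\in I_0\qquad(l<m).
\]
So the prime ideal $\hat h^{-1}[I_0]$ belongs to every $\Omega_{x_l,g_l}$.
\end{proof}

\begin{theorem}\label{nf}
The following theories are equiconsistent:
\begin{enumerate}[label=\upshape(\roman*), leftmargin=*, widest=iii]
\item $\TSTI$;
\item $\NF$;
\item $\NF+\BPI+\text{``the universe can be linearly ordered''}$.
\end{enumerate}
In particular, $\ZFC$ proves that the third theory is consistent.
\end{theorem}
\begin{proof}
The third theory extends the second. Since $\NF$ proves the axiom of infinity~\cite{Specker1953}, a model of $\NF$ gives a model of $\TSTI$ in which every type is a copy of the universe. It remains to pass from (i) to (iii).

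Let $\Psi$ consist of the following sentences, for all $j$: every non-trivial Boolean algebra with elements of type $j$ has a prime ideal, and the objects of type $j$ can be linearly ordered. By Fact~\ref{specker}, it suffices to show that each finite $\Delta\subseteq\TST+\Amb+\Psi$ is consistent.

Apply Lemma~\ref{ambiguous} to the instances of $\Amb$ in $\Delta$. The resulting structure $\mathcal{T}(X)$ satisfies $\TST$ and these instances. By Lemma~\ref{bpi}, it satisfies the sentences about prime ideals. A well-ordering of the sorts, together with the orders on them, gives a linear order of $A$ that is fixed by $G$. Hence each $X(\kappa,\Sigma)$ is linearly ordered in $\V$, lexicographically. By Lemma~\ref{key}, so is each type of $\mathcal{T}(X)$. Thus $\mathcal{T}(X)\models\Delta$.

We now examine how much set theory this argument uses for a fixed $\Delta$. The number $\ell$ is a fixed natural number, and only finitely many types are involved. Atoms are not needed. We may take $A$ to be an ordinary set, regard $X(\kappa,\Sigma)$ as a set on which $G$ acts, and define each further type as the set of finitely supported subsets of the preceding one, with the induced action. All objects in the proofs of Lemmata~\ref{least}, \ref{key}, \ref{local}, \ref{ambiguous} and~\ref{bpi} are then obtained from $\aleph_\ell$ by a fixed finite number of applications of the power set operation. This includes the structure $A$, the groups, the types and the spaces of prime ideals.

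So, for some $k$ depending only on $\Delta$, the existence of a model of $\Delta$ is provable in the following theory $Z_k$. Its axioms are those of $\ZFC$ without Power Set, formulated with Collection and the well-ordering principle, together with the assertion that $\wp(\aleph_j)$ exists and has cardinality $\aleph_{j+1}$ for each $j<k$.

By Mathias~\cite{Mathias2001}, $\TSTI$ is equiconsistent with Mac Lane set theory, and this remains so when the Kripke--Platek axioms and $V=L$ are added to the latter. For each fixed $k$, the enlarged theory proves that $L_{\aleph_{k+1}}$ exists and satisfies $Z_k$. It therefore proves that $\Delta$ has a model. If $\TSTI$ is consistent, it follows that $\Delta$ is consistent.
\end{proof}

We return to the cardinals considered in~\cite{Shen2021}. There it is shown that $2^{\fin(\mathfrak{a})}$ and $2^{\fin(\fin(\mathfrak{a}))}$ may differ, and it is asked whether their powers must agree. The answer is negative. The proof applies the parity argument of~\cite{Shen2021} to infinitely many finite sets at once.

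\begin{proposition}\label{shen}
If $\ZF$ is consistent, then it is consistent with the existence of an infinite cardinal $\mathfrak{a}$ such that
\[
2^{2^{\fin(\mathfrak{a})}}<2^{2^{\fin(\fin(\mathfrak{a}))}}.
\]
\end{proposition}
\begin{proof}
Let the set $S$ of atoms be a disjoint union of three-element sets $S_t$ for $t\in\omega\times\omega$. Consider the group of all permutations of $S$ that map each $S_t$ onto itself. For $m\in\omega$ and finite $F\subseteq\omega\times\omega$, let $H_{m,F}$ consist of those that are even on $S_t$ for all $t\in m\times\omega$ and are the identity on $S_t$ for all $t\in F$. These normal subgroups generate a filter. Let $\mathcal{W}$ be the corresponding permutation model, and take power sets in $\mathcal{W}$.

If $Z\subseteq\fin(S)$ is fixed by $H_{m,F}$, then it is fixed by $H_{0,F}$. This is because any image of a subset of $S_t$ under a permutation of $S_t$ is also its image under an even permutation.

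Suppose that $f\in\mathcal{W}$ is an injection from $\wp(\wp(S^2))$ into $\wp(\wp(\fin(S)))$. It is fixed by some $H_{m,F}$ with $F\subseteq m\times\omega$. Let $K\subseteq H_{m,F}$ consist of the permutations that move only atoms of the sets $S_{(m,i)}$, $i\in\omega$. Let $K_0$ consist of the members of $K$ that move finitely many atoms. Choose a directed $3$-cycle on each $S_{(m,i)}$, and let $c\subseteq S^2$ be the union of these cycles. Put $W=\{g(c)\mid g\in K_0\}$. Each member of $W$ is fixed by $H_{m+1,\varnothing}$, so $W\in\mathcal{W}$.

The group $K_0$ fixes $W$, and hence fixes $f(W)$. Let $g\in K$ and $Z\in f(W)$. Then $Z$ is fixed by some $H_{0,F'}$. Choose $g_0\in K_0$ agreeing with $g$ on $S_t$ for all $t\in F'$. We have $g(Z)=g_0(Z)\in f(W)$. So $K$ fixes $f(W)$, and by injectivity it fixes $W$. But a member of $K$ that is odd on every $S_{(m,i)}$ moves $W$, a contradiction.

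Since $S^2$ and $\fin(S)$ both inject into $\fin(\fin(S))$, the inequality holds in $\mathcal{W}$ for $\mathfrak{a}=|S|$. The Jech--Sochor theorem transfers it to $\ZF$.
\end{proof}

Two questions are left open. In $\V$ each sort is an infinite Dedekind finite set, so our models of $\NF$ do not satisfy countable choice.

\begin{question}
Is $\NF$ consistent with $\BPI$ together with the principle of dependent choices? Is it consistent with the Partition Principle?
\end{question}

The Partition Principle has recently been shown not to imply the axiom of choice in $\ZF$~\cite{OpenAI2026}, so Specker's refutation of choice does not by itself settle the second part.

\begin{question}
Is it decidable which universal sentences about $\leqslant$, $+$ and $\mathfrak{a}\mapsto2^\mathfrak{a}$ are provable in $\ZF$?
\end{question}

In this language there are laws that are far from obvious. For example, L\"auchli~\cite{Lauchli1961} proved that $2^{2^\mathfrak{a}}+2^{2^\mathfrak{a}}=2^{2^\mathfrak{a}}$ for every infinite $\mathfrak{a}$.

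\end{document}
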